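\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\sm}{\smallsetminus}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{Linear sci growth and semistability growth of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Funar, Giannoudovardi and Otera showed that hyperbolic groups which are simply connected at infinity (sci) have linear sci growth, and asked whether the same holds for CAT(0) groups. We prove that it does. More generally, every one-ended CAT(0) group has linear semistability growth.

\vspace{0.1cm}
\noindent {\bf Keywords:} simple connectivity at infinity, semistability, CAT(0) groups, Tits boundary, real trees.

\vspace{0.1cm}
\noindent {\bf MSC Subject:} 20F65, 20F67, 57M07.
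\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a non-compact, simply connected, proper geodesic space with a base point $o$. We write $B(o,r)$ for the closed ball of radius $r$ about $o$.

\begin{definition}
The {\em sci growth} $V_Z(r)$ is the infimum of the numbers $N\geq r$ such that every loop in $Z\sm B(o,N)$ is null-homotopic in $Z\sm B(o,r)$. The space is {\em simply connected at infinity} (sci) if $V_Z(r)$ is finite for all $r$.
\end{definition}

When loops near infinity cannot be contracted, one may still try to push them further out.

\begin{definition}\label{defS}
Suppose that $Z$ is one-ended. The {\em semistability growth} $S_Z(r)$ is the infimum of the numbers $N\geq r$ for which the following holds. Let $\gamma$ be a proper ray and $\ell$ a loop based at $\gamma(0)$, both in $Z\sm B(o,N)$. Then $\ell$ can be moved off any given compact set by a homotopy in $Z\sm B(o,r)$ whose base point travels along $\gamma$. The space is {\em semistable} if $S_Z(r)$ is finite for all $r$.
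\end{definition}

These functions were introduced in \cite{FO,FGO}. Both are at least $r$, and we call them {\em linear} when they are bounded above by an affine function. For a finitely presented group $G$, one takes for $Z$ a Cayley complex of $G$, or a CAT(0) space on which $G$ acts geometrically (properly and cocompactly by isometries). Finiteness and linearity of the two functions do not depend on this choice and are quasi-isometry invariants of $G$; see \cite{FO,FGO}.

Funar, Giannoudovardi and Otera \cite{FGO} proved that sci hyperbolic groups have linear sci growth. They also treated Coxeter groups, some amalgams and some non-uniform lattices. Cocompact lattices in semisimple Lie groups had been treated in \cite{FO}. The introduction of \cite{FGO} ends with the corresponding question for {\em CAT(0) groups}, that is, groups acting geometrically on a proper CAT(0) space. We answer it with no further hypothesis.

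\begin{theorem}\label{sci}
Every sci CAT(0) group has linear sci growth.
\end{theorem}

As in the hyperbolic case, this comes from a statement in which sci plays no role.

\begin{theorem}\label{main}
Let $G$ be a one-ended group acting geometrically on a proper CAT(0) space $X$. There is a constant $\lambda$ such that, for every choice of base point,
\[ S_X(r)\leq \lambda r\qquad\text{for all } r\geq 1. \]
\end{theorem}

Semistability is not assumed in Theorem \ref{main}. Whether $S_X(r)$ is always finite is the question studied by Geoghegan and Swenson \cite{GS}, who settled it for groups without rank one elements. Shepherd \cite{Sh} settled it for cubulated groups. These two results are qualitative.

The proof for hyperbolic groups rests on a condition of Bestvina and Mess \cite{BM} which forces the boundary to be locally connected. CAT(0) boundaries need not be locally connected, as $F_2\times\Z$ shows, and we argue by contradiction instead. If the growth is not linear, a limit of covering spaces yields a partition of the boundary minus a point, which we call a cut. The main new step is to slide these covering spaces along the axes of elements of $G$. This shows that certain pieces of a cut have finite stabilizers, whereas an action on a real tree shows that their stabilizers are infinite.

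Several ideas are borrowed. Passing from large balls to a horoball goes back to \cite{BM}. That a failure of semistability gives a weak cut point whose Tits ball of radius $\pi/2$ separates the boundary is due to \cite{GS}. The use of real trees follows the proofs of the cut point theorems by Bowditch, Levitt, Swarup, Swenson and Papasoglu \cite{Bo,Le,Swa,Swe,PS}. We also use the recent theorem of Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW} that torsion subgroups of CAT(0) groups are finite. This last result is not needed when $G$ is virtually torsion-free.

\section{Proof of Theorem \ref{main}}

\subsection{Preliminaries on CAT(0) groups}

In this section $G$ and $X$ are as in Theorem \ref{main}. We refer to \cite{BH} for the basic theory. The group $G$ is finitely presented and its finite subgroups have bounded order. An element $c$ of infinite order translates along an axis, with endpoints $c^-$ and $c^+$. It has {\em rank one} if the axis bounds no flat half-plane.

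The visual boundary $Y=\partial X$ is a continuum (a compact connected metrizable space) with more than one point. Topological terms refer to the cone topology, and $[x,y)$ is the ray from $x\in X$ to $y\in Y$. The Tits metric $d_T$ is lower semicontinuous. Points at finite Tits distance are joined by a Tits geodesic, which is a path in $Y$. Hence
\[ B_\xi=\{y\in Y : d_T(y,\xi)\leq \pi/2\} \]
is a path connected continuum. A point is {\em Tits-isolated} if it is at infinite Tits distance from all other points. We use the following results.

\begin{itemize}
\item[(F1)] There is $D\geq 0$ such that, for all $o,x\in X$, some geodesic ray from $o$ passes within $D$ of $x$ \cite{On}.
\item[(F2)] The continuum $Y$ has no cut point. If its Tits diameter exceeds $3\pi/2$, then $G$ has a rank one element. If $c$ has infinite order, then $c^n\to c^+$ uniformly on compact subsets of $\{y : d_T(y,c^-)>\pi\}$ \cite{PS}.
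\item[(F3)] If $c$ has rank one, then $c^\pm$ are Tits-isolated \cite[Chapter III]{Ba}, so $c^n\to c^+$ uniformly on compact subsets of $Y\sm\{c^-\}$. If $G$ has a rank one element, the pairs $(c^-,c^+)$ with $c$ of rank one are dense in $Y\times Y$ \cite{Ha}. In that case Tits-isolated points are dense, and every proper closed subset of $Y$ has a translate inside any given non-empty open set.
\item[(F4)] Every infinite subgroup of $G$ contains an element of infinite order \cite[Theorem 1.1]{HIJKW}.
\end{itemize}

For $c$ of infinite order, the lines parallel to an axis of $c$ fill a convex set $\R\times Q$. We denote its boundary by $\Sigma_c$. This is the suspension of $\partial Q$ with poles $c^\pm$, and it is $c$-invariant.

\begin{lemma}\label{sigma}
Let $c\in G$ have infinite order.
\begin{enumerate}
\item A finite subset of $G$ with a common fixed point in $Y$ has at least two.
\item A point of $Y$ fixed by a non-trivial power of $c$ lies in $\Sigma_c$.
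\item If $c$ does not have rank one, then $\Sigma_c$ is infinite and path connected, and it stays path connected when any one point is removed.
\item A path component of $Y$ preserved by a non-trivial power of $c$ contains $c^+$ or $c^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
We recall a standard argument; compare \cite{Swe}. Let $A\subset G$ be finite, and suppose that $C=\{x : d(x,ax)\leq t \text{ for all } a\in A\}$ is non-empty. By convexity of displacement functions, $C$ is convex and $\partial C$ is the common fixed set of $A$ in $Y$. Choose a compact set $K$ with $GK=X$. The elements $g$ for which $gK$ meets $C$ give only finitely many tuples $(g^{-1}ag)_{a\in A}$. So the centralizer of $A$ acts cocompactly on $C$, and $C$ contains a line if it is unbounded. This proves (1). Taking for $C$ the union ${\rm Min}(c^k)$ of the axes of $c^k$ proves (2).

In (3) the set $\partial Q$ is non-empty, and it suffices to show that it is not a single point. Such a point would be fixed by $c$, so ${\rm Min}(c)=\R\times Q_0$ would have $Q_0\subset Q$ unbounded. The centralizer of $c$ preserves this splitting and acts cocompactly. Thus $Q_0$ would contain a line, a contradiction.

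In (4) we may assume that $c$ itself preserves the component. Take a path $\alpha$ in it from a point $y$ to $cy$. If a point of $\alpha$ is at finite Tits distance from $c^-$, the component contains $c^-$. Otherwise $c^n\alpha\to c^+$ by (F2), and the paths $c^n\alpha$, $n\geq0$, concatenate to a path ending at $c^+$.
\end{proof}

\subsection{Semistability and covering spaces}

Let $U(o,r)$ be the unbounded component of $X\sm B(o,r)$. Its complement is bounded. A {\em configuration} $\kappa=(o,r,R,E,s)$ consists of a point $o\in X$, radii $1\leq r\leq R$, a covering space $E$ of $U(o,r)$, and a continuous section $s$ of $E$ over $U(o,R)$. The group $G$ acts on configurations. Theorem \ref{main} follows from the next statement.

\begin{proposition}\label{cover}
There is $\lambda\geq1$ such that, for every configuration, $E$ has a continuous section over $X\sm B(o,\lambda r)$ which agrees with $s$ outside a bounded set.
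\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{cover}]
Let $\gamma$ and $\ell$ be as in Definition \ref{defS} with $N=\lambda r$, and let $R\geq r$. Choose $t$ with $\gamma([t,\infty))\subset U(o,R)$. Let $H$ be the image of $\pi_1(U(o,R),\gamma(t))$ in $\pi_1(U(o,r),\gamma(t))$. The pointed covering $E$ associated with $H$ has a section $s$ over $U(o,R)$ through its base point.

The section given by the proposition agrees with $s$ at $\gamma(t)$, by uniqueness of lifts along $\gamma$. It therefore lifts the loop $\gamma|_{[0,t]}^{-1}\cdot\ell\cdot\gamma|_{[0,t]}$ to a closed loop at the base point of $E$. So the class of this loop lies in $H$, as required.
\end{proof}

Fix a configuration. If $[x,y)$ misses $B(o,r)$, it has a unique lift to $E$ which eventually agrees with $s$. We denote the initial point of this lift by $v(x,y)$ and call it the {\em value} of $y$ at $x$. If the ray misses $B(o,R)$, then $v(x,y)=s(x)$.

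The function $d(o,\cdot)$ is convex along a ray, so it keeps increasing once it exceeds its initial value. Together with homotopy lifting, this shows that $v$ is a continuous map from an open subset of $X\times Y$ to $E$.

\subsection{Cuts of the boundary}

Fix $x_0\in X$ and a non-principal ultrafilter $\omega$ on $\mathbb N$. The words ``almost every $n$'' refer to $\omega$. A sequence of configurations $\kappa_n=(o_n,r_n,R_n,E_n,s_n)$ is {\em admissible} if the distances $d_n=d(x_0,o_n)$ satisfy
\[ r_n/d_n\to 0\qquad\text{and}\qquad R_n\leq d_n+C \]
for some constant $C\geq0$. Then $\xi=\lim_\omega o_n$ lies in $Y$, and the following holds.

\begin{itemize}
\item[$(*)$] If $A\subset X$ is bounded and $F\subset Y\sm\{\xi\}$ is compact, then for almost every $n$ all the rays $[x,y)$ with $x\in A$, $y\in F$ miss $B(o_n,r_n)$.
\end{itemize}

Indeed, otherwise there are a constant $a$ and, for almost every $n$, a point $y_n\in F$ such that $[x_0,y_n)$ passes within $r_n+a$ of $o_n$. At time $t\leq d_n$ this ray and the segment $[x_0,o_n]$ are at most $2t(r_n+a)/d_n$ apart. Hence $\xi=\lim_\omega y_n\in F$, which is false.

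\begin{definition}
The {\em cut} defined by an admissible sequence is the pair $(\xi,\sim)$, where $\sim$ is the equivalence relation on $Y\sm\{\xi\}$ given by
\[ y\sim y' \iff v_n(x_0,y)=v_n(x_0,y')\ \text{ for almost every } n. \]
We call $\xi$ its {\em center}. The cut is {\em essential} if at least two classes meet $Y\sm B_\xi$.
\end{definition}

By $(*)$ and continuity of values, a cut does not depend on $x_0$. Thus $G$ permutes the cuts, and also the essential cuts.

\begin{lemma}\label{cuts}
Let $(\xi,\sim)$ be a cut.
\begin{enumerate}
\item Every continuum in $Y\sm\{\xi\}$ lies in one class.
\item Every $y\notin B_\xi$ has a neighborhood on which $v_n(x_0,\cdot)$ is constant for almost every $n$. In particular $y$ is interior to its class.
\item The union of $B_\xi$ with any class is a continuum.
\item Let $(\xi',\sim')$ be a cut with $\xi'\notin B_\xi$. Then every $y\notin\{\xi,\xi'\}$ satisfies $y\sim\xi'$ or $y\sim'\xi$.
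\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $(*)$, since the fibers of $E_n$ are discrete.

For (2), let $b=\lim_\omega(d(o_n,\cdot)-d_n)$ be the Busemann function of $\xi$. By \cite[II.9.8]{BH}, the angle between $y$ and $\xi$ exceeds $\pi/2$ at some point of $[x_0,y)$. The law of cosines then gives $b\to+\infty$ along this ray. Choose a point $x$ on it, at time $t$, with $b(x)>C+2$. Let $W$ be the neighborhood of $y$ consisting of those $y'$ for which $[x_0,y')$ is in $B(x,1)$ at time $t$.

For almost every $n$ we have $d(o_n,\cdot)>d_n+C$ on $B(x,1)$. By convexity, the rays from $x_0$ to $W$ then miss $B(o_n,R_n)$ from time $t$ on. Their lifts at time $t$ therefore lie in the connected set $s_n(B(x,1))$. For large $n$ the covering $E_n$ is defined and trivial over the convex set $B(x_0,t+1)$, so all these lifts start at the same point.

For (3), recall that if $B$ is a subcontinuum of a continuum $Y$ and $O$ is open and closed in $Y\sm B$, then $O\cup B$ is a continuum. Apply this using (2).

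For (4), suppose $y\not\sim\xi'$. The union of $B_\xi$ and the class of $y$ is a continuum which contains $y$ and $\xi$ and misses $\xi'$. By (1), $y\sim'\xi$.
\end{proof}

\begin{lemma}\label{exist}
If Proposition \ref{cover} fails, then there is an essential cut and $G$ has a rank one element.
\end{lemma}

\begin{proof}
Put $L=2D+2$ and consider a configuration. Call a geodesic ray $\gamma$ from $x$ {\em outgoing} if
\[ d(o,\gamma(t))\geq d(o,x)+t-L\qquad\text{for all } t\geq 0. \]
If $y$ is the endpoint of a ray from $o$ passing within $D$ of $x$, then $[x',y)$ is outgoing for every $x'\in B(x,1)$. Such a $y$ exists by (F1).

Call a point $x\notin B(o,r+L)$ {\em ambiguous} if two outgoing rays from $x$ give different values. Outside $B(o,R+L)$ every outgoing ray gives the value $s(x)$, so the ambiguous points form a bounded set. Suppose that they all lie in $B(o,N)$, where $N\geq r+L$. The values of outgoing rays then define a section $s'$ over $X\sm B(o,N)$. It is continuous, being locally of the form $v(\cdot,y)$, and it agrees with $s$ outside a bounded set.

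If the proposition fails, then for every large $n$ there is a configuration $\kappa_n$ with an ambiguous point outside $B(o_n,nr_n)$. Replace $R_n$ by the supremum of the distances from $o_n$ to the ambiguous points, and replace $s_n$ by the corresponding section $s'_n$. This does not change any values. Choose an ambiguous point $x_n$ with $d(o_n,x_n)>R_n-1$, and outgoing rays $[x_n,y_n)$, $[x_n,y'_n)$ with different values.

After translating by elements of $G$ and passing to a subsequence, $x_n$ converges to a point which we take as $x_0$, and $y_n\to y$, $y'_n\to y'$. The sequence $(\kappa_n)$ is admissible. Let $(\xi,\sim)$ be its cut. At time $t$ the Busemann function of $\xi$ is at least $t-L$ on $[x_0,y)$ and $[x_0,y')$, and equals $-t$ on $[x_0,\xi)$. Hence $y$ and $y'$ are at Tits distance at least $\pi$ from $\xi$. By Lemma \ref{cuts}(2) and $(*)$, for almost every $n$,
\[ v_n(x_0,y)=v_n(x_0,y_n)\neq v_n(x_0,y'_n)=v_n(x_0,y'). \]
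So the cut is essential. By Lemma \ref{cuts}(1), every Tits path from $y$ to $y'$ contains $\xi$. Thus $d_T(y,y')\geq 2\pi$, and (F2) gives a rank one element.
\end{proof}

For the rest of this section we assume that Proposition \ref{cover} fails. In particular the conclusions of Lemma \ref{exist} and all the conclusions of (F3) hold.

\subsection{Sliding along an axis}

Call an infinite set $\Theta\subset Y$ {\em solid} if every cut, essential or not, has a class containing all points of $\Theta$ with at most one exception. We call this class the {\em main class} of $\Theta$. If $c$ has infinite order and is not of rank one, then $\Sigma_c$ is solid, by Lemmas \ref{sigma}(3) and \ref{cuts}(1).

\begin{lemma}\label{slide}
Let $c\in G$ have infinite order, and let $\Theta_1,\Theta_2$ be solid sets with $c\Theta_i=\Theta_i$. Then $\Theta_1$ and $\Theta_2$ have the same main class in every cut.
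\end{lemma}

\begin{proof}
Let the cut be defined by $(\kappa_n)$. Take $x_0$ on an axis of $c$ and put $x_m=c^mx_0$. The convex function $d(o_n,\cdot)$ is at least $d_n$ on one of the two half-axes from $x_0$. Replacing $c$ by $c^{-1}$ if necessary, we may assume that this holds on $[x_0,c^+)$ for almost every $n$. We consider only these $n$. Then $(c^{-m_n}\kappa_n)$ is admissible for {\em every} sequence of integers $m_n\geq0$. We identify the fibers of $E_n$ along $[x_0,c^+)$ by path lifting.

Choose three-point sets $F_i\subset\Theta_i$. We claim that for almost every $n$ the following holds for all $m\geq0$ and $i=1,2$:

\begin{quote}
All points of $c^m(F_i\cup cF_i)$, with at most one exception, have values defined along the whole segment $[x_m,x_{m+1}]$, and these values coincide.
\end{quote}

If not, choose for almost every $n$ an integer $m_n$ at which this fails. Apply solidity to the cut defined by $(c^{-m_n}\kappa_n)$. All but at most one of the points of $F_i\cup cF_i$ lie in one class of that cut. By $(*)$ the displayed property holds at $m_n$ for almost every $n$, a contradiction.

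Fix $n$ as in the claim, and let $w_i(m)$ be the common value. Of the three points of $c^{m+1}F_i$, at least one is exceptional neither at step $m$ nor at step $m+1$. Hence $w_i(m)=w_i(m+1)$.

Now let $m\to\infty$ with $n$ fixed. Then $c^{-m}o_n\to c^-$. As in $(*)$, for $y\neq c^-$ and $m$ large, the ray $[x_m,c^my)$ misses $B(o_n,R_n)$. It follows that $w_1(m)=s_n(x_m)=w_2(m)$ for large $m$, and so $w_1(0)=w_2(0)$.

For almost every $n$ the value of the main class of $\Theta_i$ is $w_i(0)$, since each of these two values is taken by at least two points of $F_i$. The main classes therefore coincide.
\end{proof}

\subsection{Branches}

We shall use the constructions of this subsection twice. The first time, the {\em cells} will be the path components of $Y$. The second time, they will be the points of $Y$. We assume here that the chosen system of cells has the following property.

\begin{itemize}
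\item[(N)] If $(\xi,\sim)$ and $(\xi',\sim')$ are essential cuts with centers in different cells, then every $y\notin\{\xi,\xi'\}$ satisfies $y\sim\xi'$ or $y\sim'\xi$.
\end{itemize}

For path components, (N) follows from Lemma \ref{cuts}(4). For points it will be proved in \S\ref{end}.

A cell $P$ is {\em active} if it contains the center of an essential cut. Declare two points of $Y\sm P$ equivalent if they are equivalent in every essential cut centered in $P$. The resulting classes are the {\em branches} at $P$. By Lemma \ref{cuts}(1), every cell $P'\neq P$ lies in a single branch at $P$, denoted by $\beta(P,P')$. Property (N) gives, for distinct active cells,
\begin{equation}\label{nest}
Y\sm\beta(P,P')\subset\beta(P',P).
\end{equation}

Let $\delta$ be a branch at $P$ and let $g\in G$. Then
\begin{equation}\label{inside}
g\delta\subset\delta \ \text{ and }\ gP\neq P\quad\Longrightarrow\quad gP\subset\delta.
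\end{equation}
Indeed, otherwise \eqref{nest} gives $g\delta\subset\delta\subset\beta(gP,P)$. Then $g\delta=\beta(gP,P)$ contains $P$, although $\delta$ misses $P$. It follows from \eqref{inside} that the stabilizer of $\delta$ preserves $P$.

\begin{lemma}\label{fat}
Let $P$ be active and let $O\subset Y\sm P$ be a non-empty open subset of $Y$. Some branch at $P$ contains a non-empty open subset of $O$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{cuts}(2) and (3) to an essential cut. This gives a continuum $M\neq Y$ with non-empty interior. By (F3) a translate of $M$ lies in $O$, and by Lemma \ref{cuts}(1) this translate lies in one branch.
\end{proof}

\begin{lemma}\label{arch}
Let $\delta$ be a branch and suppose that $g\delta\subsetneq\delta$. Then $g$ has rank one, some point $\xi\notin\{g^+,g^-\}$ belongs to every continuum containing $g^+$ and $g^-$, and
\[ \bigcap_{n\geq0}g^n\delta\subset\{g^+\},\qquad \bigcap_{n\geq0}g^{-n}(Y\sm\delta)\subset\{g^-\}. \]
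\end{lemma}

\begin{proof}
Let $\delta$ be a branch at $P$. The element $g$ has infinite order. Distinct branches at one cell are disjoint, so $gP\neq P$, and $\delta=\beta(P,gP)$ by \eqref{inside}. Put $\delta^-=\beta(P,g^{-1}P)$. Since $g\delta$ misses $P$, we have $\delta^-\neq\delta$. By \eqref{nest},
\[ g^{-1}(Y\sm\delta)=Y\sm\beta(g^{-1}P,P)\subset\delta^-. \]
Choose an essential cut $(\xi,\sim)$ centered in $P$ in which $\delta$ and $\delta^-$ lie in different classes. For all $n\geq1$ we have $g^n\xi\in\delta$ and $g^{-n}\xi\in\delta^-$.

Let $z\in\{g^+,g^-\}$. We claim that $d_T(\xi,z)=\infty$. Since $g$ fixes $z$, we have $z\neq\xi$. One of the points $g\xi$, $g^{-1}\xi$ is not equivalent to $z$; call it $\xi_1$. Then $d_T(\xi_1,z)=d_T(\xi,z)$. If this distance were finite, a Tits geodesic from $\xi_1$ to $z$ would pass through $\xi$, and we would have $d_T(\xi_1,z)>d_T(\xi,z)$. This proves the claim.

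By (F2), $g^{\pm n}\xi\to g^\pm$. Since $g^\pm\notin B_\xi$, the point $g^+$ is interior to the class containing $\delta$, and $g^-$ is interior to the class containing $\delta^-$. So every continuum containing both points contains $\xi$. By the claim no Tits path joins them, and $g$ has rank one. Finally $g^-\notin\overline{\delta}$ and $g^+\notin\overline{\delta^-}$, so (F3) gives the two inclusions.
\end{proof}

\begin{lemma}\label{stab}
Let $\delta$ be a branch at $P$ with non-empty interior. Suppose that $c\delta=\delta$, where $c$ has infinite order and is not of rank one. Then in every essential cut $(\xi,\sim)$ centered in $P$, the sets $\delta$ and $\Sigma_c\sm\{\xi\}$ lie in the same class.
\end{lemma}

\begin{proof}
Each of the two sets lies in one class, so we may assume that $\Sigma_c\cap\delta=\emptyset$. By Lemma \ref{sigma}(2) and (4), no non-trivial power of $c$ then preserves a cell contained in $\delta$. Choose a Tits-isolated point $y\in\delta$. Its orbit $\Theta=\{c^ky : k\in\Z\}\subset\delta$ is infinite, by Lemma \ref{sigma}(2). By Lemma \ref{slide} it suffices to show that $\Theta$ is solid.

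Consider a cut with center $\xi'$, lying in a cell $P'$. The set $\Theta\sm\{\xi'\}$ misses $B_{\xi'}$, so it lies in one class if the cut is not essential. Assume that the cut is essential. If $P'=P$, then $\delta$ lies in one class. The same holds if $P'\neq P$ and $P'\not\subset\delta$, by \eqref{nest}.

There remains the case $P'\subset\delta$. Put $\eta=\beta(P',P)$. We show that at most one point of $\Theta$ lies outside $\eta$. Suppose that $c^jy,c^ky\notin\eta$ with $j\neq k$, and put $h=c^{k-j}$. Then $hP'\neq P'$ and $hP=P$. Both $\eta$ and $h\eta$ contain $P$, and both miss $c^ky$.

By \eqref{nest} we cannot have both $\eta=\beta(P',hP')$ and $h\eta=\beta(hP',P')$. If the first equality fails, then $\eta\cup P'\subset\beta(hP',P')$. The latter branch then contains $P$, so it is $h\eta$, and $\eta\subsetneq h\eta$. If the second equality fails, we get $h\eta\subsetneq\eta$ in the same way. In both cases Lemma \ref{arch} shows that $c$ has rank one, a contradiction.
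\end{proof}

The last ingredient is proved in \S\ref{tree}.

\begin{proposition}\label{infinite}
Assume {\rm (N)}. Every branch with non-empty interior has infinite stabilizer.
\end{proposition}

\subsection{End of the proof of Proposition \ref{cover}}\label{end}

We first show that (N) holds for points. Let $(\xi,\sim)$ and $(\xi',\sim')$ be essential cuts with $\xi\neq\xi'$, and suppose that the set
\[ O=\{y\in Y\sm\{\xi,\xi'\} : y\not\sim\xi' \text{ and } y\not\sim'\xi\} \]
is non-empty. By Lemma \ref{cuts}(4), $\xi'\in B_\xi$. So $B_\xi\cup B_{\xi'}$ lies in one path component $P$.

We have $O\cap P=\emptyset$. Indeed, join a point $y\in P\sm\{\xi,\xi'\}$ to $\xi$ by a path, and stop when it first meets $\{\xi,\xi'\}$. Lemma \ref{cuts}(1) gives $y\sim'\xi$ or $y\sim\xi'$. By Lemma \ref{cuts}(2) it follows that $O$ is open.

Take the path components as cells. Then $O$ is a union of branches at $P$, and by Lemma \ref{fat} one of them, say $\delta$, has non-empty interior. By Proposition \ref{infinite} and (F4), an element $c$ of infinite order preserves $\delta$, and hence $P$. By Lemma \ref{sigma}(4) we may assume that $c^+\in P$. There are two cases.

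\begin{itemize}
\item If $c$ does not have rank one, then $\Sigma_c\subset P$. By Lemma \ref{stab}, any point of $\Sigma_c\sm\{\xi,\xi'\}$ is equivalent to the points of $\delta$ in both cuts. So it lies in $O$.
\item If $c$ has rank one, then $c^+$ is Tits-isolated. Since $\xi$ and $\xi'$ are not, $c^+\notin B_\xi\cup B_{\xi'}$. For $y\in\delta\sm\{c^-\}$ the points $c^ny\in O$ converge to $c^+$. So $c^+\in O$, by Lemma \ref{cuts}(2).
\end{itemize}

Both cases contradict $O\cap P=\emptyset$. Thus (N) holds for points.

Now take the points as cells, and let $(\xi,\sim)$ be an essential cut. By Lemma \ref{fat} there are branches $\delta_1,\delta_2$ at $\xi$ which have non-empty interior and lie in different classes. By Proposition \ref{infinite} and (F4), $\delta_i$ is preserved by an element $c_i$ of infinite order. Both elements fix $\xi$.

If $c_i$ had rank one, then $\xi$ would be one of $c_i^\pm$ and $B_\xi=\{\xi\}$. By Lemma \ref{cuts}(2), $\xi$ would be a cut point of $Y$, contrary to (F2). So neither element has rank one. By Lemma \ref{sigma}(1) and (2) there is a point $z\neq\xi$ in $\Sigma_{c_1}\cap\Sigma_{c_2}$. By Lemma \ref{stab}, the class of $z$ contains both $\delta_1$ and $\delta_2$. This contradiction proves Proposition \ref{cover}. \qed

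\subsection{Proof of Proposition \ref{infinite}}\label{tree}

An action by homeomorphisms on an $\R$-tree is {\em non-nesting} if no element maps an arc onto a proper subset of itself. In such an action, an element fixing two points fixes the arc between them, and an element without fixed points translates along an invariant line \cite{Le}. Arcs are non-degenerate, and stabilizers of arcs are pointwise stabilizers. We need three results.

\begin{itemize}
\item[(T1)] Let a finitely presented group $K$ have a non-nesting action on an $\R$-tree $T$ without a global fixed point. Let $K_1,\dots,K_p$ be finitely generated subgroups, each fixing a point. Then $K$ acts isometrically on an $\R$-tree $T_0$ without a global fixed point, so that each $K_i$ fixes a point, and every subgroup fixing an arc of $T_0$ fixes an arc of $T$ \cite{Le}.
\item[(T2)] If the arc stabilizers of such a $T_0$ are finite of bounded order, then $K$ is virtually abelian or splits over a virtually cyclic subgroup relative to the $K_i$. This is a case of the relative Rips theorem \cite[Theorems 9.5 and 9.6]{BF}.
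\item[(T3)] A one-ended finitely presented group has a minimal decomposition as a finite graph of groups, possibly without edges, with two-ended edge groups and finitely presented vertex groups, such that each vertex group is virtually abelian or has no splitting over a virtually cyclic subgroup relative to its incident edge groups. To obtain it, take a JSJ decomposition over virtually cyclic groups and cut each quadratically hanging vertex along a maximal family of disjoint essential simple closed geodesics; see \cite{DS} and \cite[Sections 5 and 6]{GL}.
\end{itemize}

Suppose that $\delta$ is a branch with non-empty interior and finite stabilizer. Its complement also has non-empty interior, because $\delta$ lies in one class of an essential cut. Write $h^*=Y\sm h$, and let $\mathcal H$ be the family of translates of $\delta$ and $\delta^*$. We call the pairs $\{h,h^*\}$ {\em walls}. By \eqref{nest}, and because distinct branches at one cell are disjoint, any two distinct walls have a pair of disjoint sides.

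\smallskip
\noindent{\em Step 1: the dual tree.}
Enumerate the walls as $\{h_i,h_i^*\}$. Let $\widehat T$ be the set of functions $f:\mathcal H\to[0,1]$ such that
\[ f(h)+f(h^*)=1,\qquad f(h)f(k)=0\ \text{ if } h\cap k=\emptyset \text{ and } k\neq h^*. \]
Give it the metric $\sum_i2^{-i}|f(h_i)-f'(h_i)|$. The same definition for the first $n$ walls gives the usual finite tree dual to a nested family, with one edge for each wall. The space $\widehat T$ is the inverse limit of these trees under edge collapses, and its metric is the limit of theirs. So it is a compact $\R$-tree. Its topology is the product topology, so $G$ acts on it by homeomorphisms.

Each wall determines an open {\em edge} $\{f : 0<f(h)<1\}$. Distinct edges are disjoint, and every arc contains a subarc of an edge. Let $T$ be the $G$-invariant subtree formed by the arcs whose endpoints lie in edges. An element fixing an arc preserves a wall. Hence arc stabilizers are finite, and they have bounded order.

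Put $T_h=\{f\in T : f(h)=1\}$. We claim that
\begin{equation}\label{empty}
gh\subsetneq h\quad\Longrightarrow\quad \bigcap_{n\geq0}T_{g^nh}=\emptyset .
\end{equation}
The complements of the sets $T_{g^nh}$ are convex and increase with $n$. So if the intersection is non-empty, it contains a point $f$ of some edge, say $0<f(k)<1$. Since $f(g^nh)=1$, the set $g^nh$ meets both $k$ and $k^*$, and therefore contains one of them. Thus $\bigcap_{n\geq0} g^nh$ contains $k$ or $k^*$. But by Lemma \ref{arch} it has at most one point. This proves \eqref{empty}.

By (F3) there is $g$ with $g\delta\subsetneq\delta$. If $g$ fixed $f\in T$, then $f(g^n\delta)$ would not depend on $n$, and so would be $0$ or $1$. This contradicts \eqref{empty}, applied to $(g^{-1},\delta^*)$ or to $(g,\delta)$. Hence $G$ has no global fixed point in $T$.

The action is non-nesting. Indeed, suppose that $gI\subsetneq I$ for an arc $I$. Replacing $g$ by $g^2$, we may assume that $g$ preserves the orientation of $I$. It moves some point $p\in I$ lying in an edge $e$, and the sequence $g^np$ is strictly monotone in $I$. No positive power of $g$ preserves $e$, since the square of such a power would fix $p$. Let $h$ be the side of the wall of $e$ for which $gp\in T_h$. The edges $g^ne$ are met in order along $I$. So $gh\subsetneq h$, and $\lim g^np$ lies in every $T_{g^nh}$. This contradicts \eqref{empty}.

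In particular, an infinite subgroup of $G$ fixes at most one point of $T$.

\smallskip
\noindent{\em Step 2: if $G$ splits over a two-ended group $J$, then $J$ fixes a point of $T$.}
Let $\langle g\rangle$ be an infinite cyclic normal subgroup of $J$. The limit set $\{g^+,g^-\}$ of $J$ separates $Y$; see \cite{PS}. Write $Y\sm\{g^+,g^-\}=O_1\sqcup O_2$ with the $O_i$ open and non-empty. Each closed set $O_i\cup\{g^+,g^-\}$ is connected, since otherwise $Y$ would be disconnected or would have $g^+$ or $g^-$ as a cut point. We thus have two continua which meet exactly in $\{g^+,g^-\}$.

If $g$ fixed no point of $T$, an edge on its invariant line would give $h\in\mathcal H$ with $gh\subsetneq h$. By Lemma \ref{arch}, applied to $g$ or $g^{-1}$, the two continua would have a third common point. So $g$ has a fixed point. This point is unique, and is therefore fixed by $J$.

\smallskip
\noindent{\em Step 3: conclusion.}
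We follow Swarup's argument \cite{Swa}. Decompose $G$ as in (T3). By Step 2, each edge group fixes exactly one point of $T$. By (T1) and (T2), each vertex group which is not virtually abelian fixes a point.

Let $K$ be a virtually abelian vertex group. By (F3), $G$ preserves no probability measure on $Y$, so $K\neq G$ and $K$ contains an edge group $J$. Let $A$ be a normal abelian subgroup of finite index in $K$. Then $A$ fixes the unique fixed point of $A\cap J$, and $K$ fixes the unique fixed point of $A$.

Thus every vertex stabilizer of the Bass--Serre tree fixes exactly one point of $T$. Adjacent stabilizers fix the same point, because their intersection is infinite. So $G$ fixes a point of $T$, contrary to Step 1. This proves Proposition \ref{infinite} and completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{sci}}

Let $G$ be an infinite sci CAT(0) group. If $G$ is two-ended, it is quasi-isometric to $\Z$ and there is nothing to prove.

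Suppose that $G$ is one-ended; here we argue as in \cite{FGO}. By (F1), a loop outside $B(o,\lambda r+2D+2)$ is based on a ray which misses $B(o,\lambda r+1)$. By Theorem \ref{main} it can be pushed arbitrarily far out while avoiding $B(o,r)$. Once it is far enough, it contracts outside $B(o,r)$. Hence $V_X(r)\leq\lambda r+2D+2$ for $r\geq1$.

Suppose finally that $G$ has infinitely many ends. By Dunwoody's theorem \cite{Du}, it is the fundamental group of a finite graph of groups with finite edge groups and with vertex groups having at most one end. Let $G_1,\dots,G_k$ be the one-ended vertex groups. They are CAT(0) groups, because vertex groups of a splitting of a CAT(0) group over convex subgroups, in particular over finite ones, are CAT(0) \cite{HR}. By \cite{PW}, $G$ is quasi-isometric to $G_1*\dots*G_k*F_2$. We may therefore work with the universal cover $Z$ of a wedge of two circles and of presentation complexes of the $G_i$. This space is a tree of lines and of copies of the Cayley complexes $Z_i$, glued at cut vertices.

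Each $Z_i$ is sci. Indeed, take the base vertex $o$ in a copy of $Z_i$, and retract $Z$ onto this copy by collapsing everything else to the attaching vertices. A disk in $Z\sm B(o,r)$ with boundary in $Z_i$ retracts to a disk in $Z_i\sm B(o,r)$. By the one-ended case there is $a\geq1$ such that $V_{Z_i}(t)<at+a$ for all $i$, all $t\geq0$ and all base vertices.

Consider an edge loop in $Z\sm B(o,ar+a)$. It is homotopic, within its image, to a product of conjugates of loops each lying in one copy of some $Z_i$. If the copy misses $B(o,r)$, the loop contracts inside it. Otherwise let $o'$ be the vertex of the copy nearest to $o$, and put $d=d(o,o')\leq r$. The ball $B(o,r)$ meets the copy in its ball of radius $r-d$ about $o'$. The distance from the loop to $o'$ exceeds
\[ ar+a-d\geq a(r-d)+a. \]
So the loop contracts in the copy outside $B(o,r)$. Since every loop is homotopic to an edge loop by a uniformly bounded homotopy, $V_Z$ is linear. \qed

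\section{Further remarks}

\begin{remark}
Theorem \ref{sci} applies to a hyperbolic group only when that group is CAT(0), and the preprint \cite{OA} constructs one which is not. The last argument, combined with \cite{FGO}, gives a statement containing both theorems: a finitely presented sci group has linear sci growth whenever each one-ended vertex group of its Dunwoody decomposition is CAT(0) or hyperbolic.
\end{remark}

\begin{remark}
One-endedness cannot be dropped from Theorem \ref{main}. In the tree of planes on which $\Z^2*\Z$ acts, take a large circle about $o$ in a plane, and a ray which starts on this circle and leaves the plane at once. The circle cannot be pushed to infinity along this ray in the complement of $B(o,1)$.
\end{remark}

\begin{remark}
Linear growth is the smallest possible, so Theorems \ref{sci} and \ref{main} determine both quasi-isometry invariants. Our proof gives no estimate for $\lambda$. For one-ended hyperbolic groups the argument of \cite{FGO} gives a bound of the form $r+C$. We have not been able to decide whether such a bound holds for every $X$ as in Theorem \ref{main}.
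\end{remark}

\end{document}
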